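\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ree}{{}^2G_2}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\mathbf L}
\newcommand{\ls}{\lesssim}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Pseudofinite groups of finite dimension]{Finite-dimensional pseudofinite groups of arbitrary dimension, without CFSG}
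\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Karhum\"aki and Wagner described the pseudofinite groups of additive and fine dimension at most $3$ without using the classification of finite simple groups (CFSG). We remove both the bound on the dimension and the additivity. Without CFSG, we show that a pseudofinite group with a fine finite dimension is, modulo its soluble radical, a finite extension of a direct product of finitely many (twisted) Chevalley groups over pseudofinite fields. In particular, the identification of the simple pseudofinite groups of finite SU-rank does not depend on CFSG.
\end{abstract}

\maketitle

\section{Introduction}

An infinite group or field is \emph{pseudofinite} if it is elementarily equivalent to an ultraproduct of finite ones. By work of Wilson \cite{Wilson}, completed by Ryten \cite{Ryten}, the simple pseudofinite groups are the simple (twisted) Chevalley groups over pseudofinite fields. The proof starts from the classification of finite simple groups (CFSG).

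These groups are supersimple of finite SU-rank \cite[Theorem 4.1]{Macpherson}, so they carry a fine dimension in the sense of Wagner \cite{Wagner2020} (see Section~\ref{sec:dim}). One may ask whether such a dimension can take the place of CFSG. For SU-rank $3$ this was asked in \cite{EJMR} and \cite{Macpherson}. Karhum\"aki and Wagner \cite{KW} answered the question: without CFSG, a pseudofinite group of additive and fine dimension at most $3$ is soluble-by-finite or, up to a finite kernel and finite index, isomorphic to $\PSL_2(F)$. We know of no CFSG-free identification in higher dimension. The later papers \cite{KR,HK} use CFSG to identify simple factors.

Our main result covers every dimension, and does not require additivity.

\begin{theorem}[Without CFSG]\label{th:main}
Let $\Gamma$ be a pseudofinite finite-dimensional group with fine dimension. Then $\Rad(\Gamma)$ exists and is definable, and $\Gamma/\Rad(\Gamma)$ has a definable normal subgroup of finite index of the form $G_1\times\dots\times G_k$, where $k\geq0$ and each $G_j$ is a definable simple (twisted) Chevalley group over a pseudofinite field.
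\end{theorem}

The main theorem of \cite{KW} is the case of dimension $3$ (Remark~\ref{rem:small}). For definably simple groups we obtain a characterisation (Corollary~\ref{cor:main}).

As in \cite{KW}, `without CFSG' allows the use of individual characterisation theorems from finite group theory. We need more of them than \cite{KW} does, and some are deep. They are listed in Section~\ref{sec:finite}. None assumes CFSG, or that the proper simple sections of the group are known. This matters here, because induction on the dimension says nothing about simple sections of bounded order.

The proof splits according to the $2$-rank. For infinite $2$-rank we follow the plan used by Alt\i nel, Borovik and Cherlin \cite{ABC} for groups of finite Morley rank of even type: pushing up, amalgams, and Niles' construction of a BN-pair \cite{Niles}. Connected components are not available, and Lemma~\ref{lem:connected} replaces them. For finite $2$-rank we prove a generation statement for centralisers of involutions. We combine it with the $2$-balanced functor of Gorenstein and Walter \cite{GW}, and with a version up to finite index of the nilpotent signalizer functor theorem (cf.\ \cite{BN}). The last configuration is of the kind studied by Harris and Solomon \cite{HS}, and we treat it directly.

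Ultraproducts of alternating groups are definably simple but have no fine dimension. For simple groups, Theorem~\ref{th:main} reduces a CFSG-free proof of Wilson's theorem to the following variant of \cite[Question 1.3]{KW}, which we leave open.

\begin{question}
Is there a proof without CFSG that every simple pseudofinite group has a fine finite dimension?
\end{question}

Section~\ref{sec:background} collects the results we quote, and Section~\ref{sec:proofs} contains the proofs.

\section{Background results}\label{sec:background}

Our notation for a group $X$ is as follows.
\begin{enumerate}[-]
\item $\Rad(X)$ is the largest soluble normal subgroup, when there is one, and $X^\#=X\setminus\{1\}$.
\item For finite $X$, we write $X^\infty$ for the last term of the derived series, $O(X)$ for the largest normal subgroup of odd order, and $r(X)$ for the sectional $2$-rank. The \emph{$p$-rank} is the largest rank of an elementary abelian $p$-subgroup. For a $p$-group we just say \emph{rank}.
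\item A \emph{$2$-component} is a perfect subnormal subgroup $L$ with $L/O(L)$ quasisimple. It is a \emph{component} if it is quasisimple.
\item A subgroup of even order is \emph{tightly embedded} if it meets each of its other conjugates in a group of odd order.
\item A \emph{Bender group} is one of $\SL_2(q)$, $\mathrm{Sz}(q)$, $\mathrm{SU}_3(q)$, $\mathrm{PSU}_3(q)$, where $q>8$ is a power of $2$.
\end{enumerate}

\subsection{Needed results from finite group theory}\label{sec:finite}

We use the Feit--Thompson and Brauer--Fowler theorems, coprime action and Thompson's $P\times Q$-lemma freely. The same goes for standard properties of the groups of Lie type \cite{GLS3}: their automorphisms, multipliers, root subgroups and parabolic subgroups, the Borel--Tits theorem, Dickson's list of subgroups of $\PSL_2(q)$, and the maximal subgroups of $\Ree(q)$ \cite{LN}. All groups in this subsection are finite.

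\begin{theorem}\label{th:recognition}
A non-abelian simple group $X$ of sufficiently large order is of Lie type in each of the following cases.
\begin{enumerate}
\item \textup{(Bender \cite{Bender})} $X$ has a strongly embedded subgroup.
\item \textup{(Tits \cite{Tits}, Fong--Seitz \cite{FS})} $X$ has a BN-pair of rank at least $2$ with $B=O_2(B)(B\cap N)$.
\item \textup{(Gorenstein--Harada \cite{GH}, with \cite{Bombieri} for groups of Ree type)} $r(X)\leq4$.
\item \textup{(Aschbacher \cite{A77})} $X$ has a tightly embedded subgroup with generalised quaternion Sylow $2$-subgroups.
\item \textup{(Aschbacher \cite{A77}, Harris \cite{Harris})} Some involution $z$ lies in a $2$-component $L$ of $C_X(z)$ such that $L/O(L)$ is of Lie type over a sufficiently large field of odd order.
\end{enumerate}
\end{theorem}

\begin{theorem}[Aschbacher \cite{A74}]\label{th:core}
Let $X$ be simple of $2$-rank at least $3$, with Sylow $2$-subgroup $S$. If a proper subgroup contains $N_X(P)$ for every $P\leq S$ of rank at least $2$, then $X$ is $\PSL_2(2^n)$, $\mathrm{Sz}(2^n)$, $\mathrm{PSU}_3(2^n)$ or $J_1$.
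\end{theorem}

A subgroup $L$ as in the next statement would be standard by Aschbacher's component theorem \cite{A75}. Griess, Mason and Seitz \cite{GMS} exclude this.

\begin{theorem}\label{th:terminal}
A simple group $X$ has no Bender subgroup $L$ such that $C_X(L)$ has even order and $L$ is a component of $C_X(t)$ for every involution $t\in C_X(L)$.
\end{theorem}

The following is a case of the local $C(G,T)$-theorem, applied to $X/O(X)$.

\begin{theorem}[Baumann \cite{Baumann}, Aschbacher \cite{A81}; see also \cite{BHS}]\label{th:CGT}
Suppose that $X/O_2(X)$ is a Bender group and that $L=X^\infty$ does not centralise $O_2(X)$. If no non-trivial characteristic subgroup of a Sylow $2$-subgroup is normal in $X$, then $L$ is a \emph{block}. That is, $V=O_2(L)$ is elementary abelian and central in $O_2(X)$, $L/V\cong\SL_2(q)$, and $V/C_V(L)$ is the natural module.
\end{theorem}

\begin{theorem}[Delgado--Stellmacher \cite{DS}]\label{th:DS}
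Suppose that $B=P_1\cap P_2$ contains no non-trivial normal subgroup of $\gen{P_1,P_2}$. For $i=1,2$ assume that $C_{P_i}(O_2(P_i))\leq O_2(P_i)$ and that $P_i=P_i^*B$, where $O_2(P_i)\leq P_i^*\trianglelefteq P_i$, the quotient $P_i^*/O_2(P_i)$ is a Bender group, and $B\cap P_i^*$ is a Sylow $2$-normaliser in $P_i^*$. Then the amalgam $P_1\geq B\leq P_2$ is isomorphic to the amalgam of the two minimal parabolic subgroups over a Borel subgroup in a group $X$ with $X_0\leq X\leq\Aut(X_0)$, where $X_0$ is simple of Lie rank $2$ and characteristic~$2$.
\end{theorem}

\begin{theorem}[Goldschmidt \cite{Goldschmidt}]\label{th:functor}
Let an elementary abelian $2$-group $E$ of rank at least $3$ act on $X$. Let $\psi$ be a \emph{signalizer functor}: for $e,f\in E^\#$, the group $\psi(e)\leq C_X(e)$ is $E$-invariant of odd order, and $C_{\psi(e)}(f)\leq\psi(f)$. Then the \emph{completion} $\Psi=\gen{\psi(e):e\in E^\#}$ has odd order, and $C_\Psi(e)=\psi(e)$ for all $e\in E^\#$.
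\end{theorem}

\begin{fact}\label{fact:pgroups}
Let $P$ be a $p$-group, with $p=2$ in \textup{(2)--(4)}.
\begin{enumerate}
\item The sectional rank of $P$ is bounded in terms of the largest rank of a normal elementary abelian subgroup.
\item \textup{(MacWilliams \cite{MacWilliams})} If $r(P)\geq5$, then $P$ has a normal elementary abelian subgroup of order $8$.
\item \textup{(Harada \cite{Harada})} If $P$ has a self-centralising elementary abelian subgroup of order $8$, then $r(P)\leq4$.
\item \textup{(Suzuki)} If $P$ has a self-centralising four-group, then $P$ is dihedral or semidihedral.
\end{enumerate}
\end{fact}

\subsection{Commensurability and almost operators}

For subgroups $H,K$ of a group we write $H\ls K$, and say that $K$ \emph{almost contains} $H$, when $|H:H\cap K|$ is finite. If also $K\ls H$, they are \emph{commensurable}, written $H\simeq K$. We put
$$\widetilde N_K(H)=\{k\in K:H^k\simeq H\},\qquad \widetilde Z(H)=\{h\in H:H\ls C_H(h)\}.$$

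\subsection{Finite-dimensional groups}\label{sec:dim}

Following \cite{Wagner2020}, a theory is \emph{finite-dimensional} if each non-empty interpretable set has a dimension in $\mathbb N$, depending only on its formula and the type of its parameters, subject to three rules. Finite sets have dimension $0$. The dimension of a union of two sets is the larger of their dimensions. If all fibres of an interpretable surjection $X\to Y$ have dimension at least $d$, then $\dim X\geq\dim Y+d$. The dimension is \emph{fine} if infinite sets have positive dimension.

\begin{fact}\label{fact:dim}
Let $\Gamma$ be a group interpretable in a theory with fine dimension, and let $H\leq\Gamma$ be definable.
\begin{enumerate}
\item $\dim\Gamma\geq\dim H+\dim(\Gamma/H)$, and $\dim H=\dim\Gamma$ exactly when $H$ has finite index.
\item \textup{(icc$^0$)} For each uniformly definable family of subgroups there is $m$ such that no chain of successive intersections of its members has $m$ steps of index at least $m$.
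\item $\widetilde N_\Gamma(H)$ and $\widetilde Z(H)$ are definable, and $\widetilde Z(H)'$ is finite.
\item \textup{(Schlichting, see \cite[Theorem 4.2.4]{Wagner2000})} $\widetilde N_\Gamma(H)$ normalises a definable subgroup commensurable with $H$.
\item \textup{(Hempel \cite[Theorem 4.7]{Hempel})} The nilpotent normal subgroups of $\Gamma$ generate a nilpotent group.
\end{enumerate}
\end{fact}

Part (1) is immediate from the rules. The other parts are in \cite[Section 2]{KW}, where additivity enters their proofs only through (1).

A definable soluble group $H$ has a finite series of definable characteristic subgroups with abelian factors. Indeed, the last non-trivial term $D$ of its derived series is generated by a definable set, so $Z(C_H(D))$ is definable and contains $D$, and we may continue in the quotient.

\subsection{Pseudofinite groups}\label{sec:pf}

Let $\Gamma$ be an ultraproduct of finite groups. A subset is \emph{internal} if it is an ultraproduct of subsets. `Definable' will refer to the language of groups, so definable sets are internal. By \L o\'s' Theorem, finite group theory applies to internal groups.

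\emph{All subgroups below are internal, except possibly almost normalisers.} Terms such as $p$-group, odd order, cyclic, perfect, simple, Sylow and generated are meant internally, as are $O_p(X)$ and $X^\infty$. The words \emph{finite}, \emph{soluble} and \emph{nilpotent} keep their literal meaning. Thus finite index, rank or exponent means that the number in question is a standard integer.

If $\Gamma$ has a fine dimension, then
\begin{equation}\label{eq:product}
\text{no subgroup is a direct product of infinitely many non-abelian groups.}
\end{equation}
Otherwise, split the factors into any finite number of infinite internal families. For each family take an element which is non-central in these factors and trivial elsewhere. The centralisers of these elements violate icc$^0$.

By \eqref{eq:product}, an infinite simple subgroup of Lie type has finite Lie rank. It is then a (twisted) Chevalley group over a pseudofinite field, and we call it a \emph{Chevalley group} for short.

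\begin{fact}\label{fact:chevalley}
A Chevalley group is the square of one of its conjugacy classes \cite{EG}. Its root subgroups are definable, and any group elementarily equivalent to it is a simple (twisted) Chevalley group over a pseudofinite field \cite[Chapter 5]{Ryten}.
\end{fact}

\section{Proofs of our results}\label{sec:proofs}

We argue by induction on the dimension. Until Section~\ref{sec:end} we fix the following setting.

\begin{quote}
$\Gamma$ is an ultraproduct of finite groups with a fine dimension. Every definable subgroup of infinite index satisfies the conclusion of Theorem~\ref{th:main}, the factors being internally of Lie type. $G$ is an infinite non-abelian simple subnormal subgroup of $\Gamma$.
\end{quote}

We shall show that $G$ is of Lie type. We write $C(X)$ and $N(X)$ for centralisers and normalisers in $G$, and $p$ denotes a standard prime.

\subsection{Useful lemmas}

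We do not yet know that $G$ is definable. Call $H\leq G$ \emph{closed} if $H=G\cap D$ for a definable $D\leq\Gamma$. If $H<G$, then $H$ has infinite index in $G$, so the inductive hypothesis applies to $D$. As $H$ is subnormal in $D$, we obtain the following.
\begin{enumerate}[-]
\item $\Rad(H)=H\cap\Rad(D)$ has a finite $H$-invariant series whose factors embed $H$-equivariantly in definable abelian sections of $D$. We call them the \emph{abelian factors} of $H$.
\item $H/\Rad(H)$ has a normal subgroup of finite index which is a direct product of finitely many Chevalley groups, the \emph{simple factors} of $H$.
\end{enumerate}

A \emph{hull} $\hat X$ of a subgroup $X$ is a definable subgroup of least dimension which almost contains $X$. It is almost contained in every definable group which almost contains $X$, so it is unique up to commensurability. For $X\leq G$ put
$$d(X)=\dim\hat X,\qquad \cN(X)=G\cap\widetilde N_\Gamma(\hat X).$$
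Then $\cN(X)$ is closed and contains $\widetilde N_G(X)$. If $X\ls Y$ and $d(X)=d(Y)$, then $Y\ls\hat X$.

\begin{definition}
A \emph{$p$-unipotent} group is a $p$-group of finite exponent. A $p$-unipotent group $R\ls H$ is \emph{full} in $H$ if every $p$-unipotent subgroup of $H$ which almost contains $R$ is commensurable with $R$.
\end{definition}

A $p$-unipotent group of finite rank is finite.

\begin{lemma}\label{lem:unipotent}
Every $p$-subgroup $P$ of $\Gamma$ normalises a definable $p$-unipotent group $D$ such that $P/(P\cap D)$ has finite rank. Every $p$-unipotent subgroup lies in a definable nilpotent $p$-unipotent subgroup.
\end{lemma}

\begin{proof}
Choose $D$ of maximal dimension among the definable soluble $p$-unipotent groups normalised by $P$, and work in $N_\Gamma(D)/D$. Suppose that the image of $P$ has infinite rank. By Fact~\ref{fact:pgroups}(1) it has an infinite normal elementary abelian subgroup $A$. By Fact~\ref{fact:dim}(4), $A$ has a $P$-invariant hull $K$. The centraliser of any element of $A$ almost contains $K$, so $A\ls Z=\widetilde Z(K)$. As $Z'$ is finite, $C_Z(Z')$ is nilpotent and has finite index in $Z$. Its $p$-elements $x$ with $x^p\in Z'$ form an infinite definable $P$-invariant $p$-unipotent group. This contradicts the choice of $D$.

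If $P$ is $p$-unipotent, then $PD$ is a finite extension of $D$, hence definable and soluble. We show that such a group $X$ is nilpotent by induction along a definable abelian series. Let $Y\trianglelefteq X$ be nilpotent with $X/Y$ abelian. An extension of a nilpotent $p$-group of finite exponent by a finite $p$-group is nilpotent \cite{Baumslag}. So each $Y\gen x$ is nilpotent and normal, and Fact~\ref{fact:dim}(5) applies.
\end{proof}

Thus a Sylow $p$-subgroup $P$ of any $H\leq G$ has a normal $p$-unipotent subgroup which almost contains every $p$-unipotent subgroup of $P$. By Sylow's theorem it is full in $H$, and the full subgroups of $H$ are conjugate up to commensurability.

\begin{lemma}\label{lem:normaliser}
Let $1\neq X\leq G$.
\begin{enumerate}
\item If $X$ is infinite and lies in a proper closed subgroup, then $\cN(X)<G$.
\item If $X$ has odd order or lies in a proper closed subgroup, then $N(X)$ lies in a proper closed subgroup.
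\item If $X$ is infinite and $p$-unipotent, then $\cN(X)$ has a normal $p$-unipotent subgroup $X^*\simeq G\cap\hat X$, and so is proper. If $X$ is full in a closed subgroup, then $X^*\simeq X$.
\item If $X$ has infinite index in a $p$-unipotent group $Y\leq G$, then it has infinite index in $Y\cap\cN(X)$. Hence a group $R$ which is full in $H\cap\cN(R)$ is full in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\hat X$ normalised by $\cN(X)$. In (1), $G\cap\hat X$ is non-trivial and proper, so it is not normal in $G$. For (2), a group of odd order may be replaced by a non-trivial characteristic abelian subgroup, which lies in a centraliser. If $X$ is finite then $N(X)$ is closed, and otherwise we use (1).

For (3) take $X^*=O_p(G\cap\hat X)$, which has finite index in $G\cap\hat X$ and finite exponent by Lemma~\ref{lem:unipotent}. A closed group which almost contains $X$ almost contains $X^*$. For (4) take the least $i$ such that $X$ has infinite index in $XZ_i(Y)$. This group normalises $XZ_{i-1}(Y)\simeq X$.
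\end{proof}

For a proper closed $H$, take the preimage in $H$ of the product of the simple factors of characteristic $p$, and let $H^{[p]}$ be the last term of its derived series. This group has no proper subgroup of finite index. We put $H^+=H^{[2]}$.

\begin{lemma}\label{lem:structure}
Let $H$ be a proper closed subgroup.
\begin{enumerate}
\item $H$ has a normal subgroup $\theta_p(H)$ which is full in $O_p(H)$.
\item $\Rad(H)/\theta_p(H)$ and $H/\theta_p(H)H^{[p]}$ have finite $p$-rank.
\item $O_2(H^+)\leq\theta_2(H)$, and $H^+/O_2(H^+)$ is a central product of quasisimple groups of Lie type, with centre of odd order.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A full subgroup $X$ of $O_p(H)$ is unique up to commensurability, so $H\leq\cN(X)$. Take $X^*\cap H$, or the trivial group if $X$ is finite.

(2) Let $A$ be the $p'$-part of an abelian factor. Suppose that $H/C_H(A)$ has an infinite elementary abelian $p$-subgroup $E$. Then $[A,E]$ is the direct sum of the groups $[C_A(F),E]$, where $F$ runs over the hyperplanes of $E$. As $E$ is faithful, there is an infinite internal family of independent hyperplanes $F_i$ with elements $0\neq a_i\in[C_A(F_i),E]$. For an internal set $I$ we have $C_E(\sum_{i\in I}a_i)=\bigcap_{i\in I}F_i$. Disjoint infinite sets $I$ now contradict icc$^0$.

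Let $K$ be the intersection of the finitely many groups $C_H(A)$. Then $H/K$ has finite $p$-rank, so $H^{[p]}\leq K$. The group $K\cap\Rad(H)$ centralises its $p'$-chief factors, so it has a normal Sylow $p$-subgroup. Finally, the simple factors of characteristic other than $p$ have finite $p$-rank. This gives (2).

(3) The Frattini quotient of $O_2(H)/\theta_2(H)$ is finite, so $H^+$ centralises it. Being generated by elements of odd order, $H^+$ centralises $O_2(H)/\theta_2(H)$. Since $H^+\leq K$, the radical of the perfect group $H^+/(H^+\cap\theta_2(H))$ is hypercentral, hence central. The simple factors involved have multipliers of odd order.
\end{proof}

\subsection{The identification lemma for infinite $2$-rank}

In this subsection `unipotent' means $2$-unipotent. A \emph{local} subgroup is a closed subgroup $H$ with $O_2(H)\neq1$. By Lemma~\ref{lem:normaliser}(3), the normaliser of a non-trivial unipotent group lies in a local subgroup.

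\begin{definition}
A \emph{rank one subgroup} is a perfect $L\leq G$ such that $\bar L=L/O_2(L)$ is an infinite Bender group. It \emph{lies over} a unipotent group $R$ if some $R_0\simeq R$ normalises $L$ and is a Sylow $2$-subgroup of $LR_0$.
\end{definition}

In this situation we put $S_L=R_0\cap L$, and $T_L$ denotes a complement to $S_L$ in $N_L(S_L)$. The group $R_0$ induces a finite group of outer automorphisms on $\bar L$, as it has finite exponent. So we always shrink $R_0$ to have $R_0=S_LO_2(LR_0)$. Note that $[R_0,T_L]\leq S_L$, whence $T_L\leq\cN(R)$.

Let $R$ be full in a proper closed subgroup $H$. By Lemma~\ref{lem:structure}, $R\simeq\theta_2(H)S^+$ for a Sylow $2$-subgroup $S^+$ of $H^+$. This $S^+$ is unique, since distinct Sylow $2$-subgroups of $H^+$ are not commensurable. Let $\cL_H(R)$ consist of the groups $P^\infty$, where $P\geq S^+$ is a parabolic subgroup of $H^+$ with Levi factor of rank one. These are rank one subgroups over $R$, and they generate $H^+$. The Frattini argument gives
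\begin{equation}\label{eq:frattini}
H=\gen{\cL_H(R)}\,(H\cap\cN(R)).
\end{equation}
Two distinct members of $\cL_H(R)$ share no infinite subgroup of odd order, since the tori attached to distinct simple roots have finite intersection.

\begin{lemma}\label{lem:standard}
Let $R$ be full in a proper closed subgroup $H$, and let $L\leq H$ be a rank one subgroup over $R$. Then $L\in\cL_H(R)$. If $O_2(L)=1$, then $L$ is a component of $H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:structure}(2), $L\leq(\theta_2(H)H^+)^\infty=H^+$. Let $P$ be minimal among the parabolic subgroups of $H^+$ containing $X=L(R_0\cap H^+)$. Then $S^+\leq P$ by the uniqueness of $S^+$, and $O_2(X)\leq O_2(P)$ by the Borel--Tits theorem. So $\bar L$ embeds in $K=(P/O_2(P))^\infty$, and $\bar S_L$ has finite index in a Sylow $2$-subgroup of $K$.

Comparing orders, $K$ has only one quasisimple factor. The involutions of $\bar S_L$ are central in $\bar S_L$, whereas non-trivial elements of the root groups of two adjacent simple roots never commute. Hence $K$ is a Bender group. Now $Z(\bar S_L)$ is a line over a subfield of the field of $K$, and it has finite index in the centre of the Sylow subgroup. So the two fields coincide, the Sylow $2$-subgroups have the same order, and $\bar L=K$.

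Thus $L\leq P^\infty\leq LO_2(P)$, and the normaliser of $L$ almost contains $P^\infty$. As $P^\infty$ is perfect and has no proper subgroup of finite index, $L=P^\infty$. If $O_2(L)=1$, then $L$ covers a simple factor of rank one, and $L=(LO_2(H^+))^\infty\trianglelefteq H^+$.
\end{proof}

\begin{lemma}\label{lem:connected}
Let $L$ be a rank one subgroup over $R$. Then $S_L$ has no proper $T_L$-invariant subgroup of finite index. In particular $S_L=[S_L,T_0]$ whenever $T_0$ has finite index in $T_L$.
\end{lemma}

\begin{proof}
Write $S=S_L$, $T=T_L$ and $Y=O_2(L)$, and suppose that there is such a subgroup. For a suitable finite field $k$ of characteristic $2$, there is then a non-zero $v\in\operatorname{Hom}(S,k^+)$ which is a $T$-eigenvector with character $\chi$ of finite order $m$. The Frattini quotient of $\bar S$ is an infinite irreducible $T$-module, so $v$ is non-zero on $Y$. Regard $v$ as an $S$-fixed vector of the $k\bar L$-module $\operatorname{Hom}(Y,k^+)$, and let $W$ be the submodule it generates.

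Let $\lambda\neq0$ be an $S$-invariant linear form on $W$, and put $f(g)=\lambda(gv)$ for $g\in\bar L$. We have $f(ugu'h)=\chi(h)f(g)$ for $u,u'\in\bar S$ and $h\in\bar T$. So $f^m$ is constant on each of the two Bruhat cells $\bar S\bar T$ and $\bar Sw\bar S\bar T$.

Let $Z$ be the centre of $\bar S^w$. It is an infinite elementary abelian group meeting $\bar S\bar T$ trivially. By Lemma~\ref{lem:unipotent}, $S$ has finite class $c$. So all $c$-fold differences of $f|_Z$ vanish, that is, $f|_Z$ is a polynomial function of degree less than $c$ on the $\mathbb F_2$-space $Z$. Then $f^m|_Z$ has degree less than $cm$, which is less than the rank of $Z$. Therefore
$$0=\sum_{z\in Z}f(z)^m=f(1)^m+(|Z|-1)f(w)^m=f(1)^m+f(w)^m.$$
As $f\neq0$, we get $\lambda(v)\neq0$. Hence $W/kv$ has no non-zero $S$-invariant linear form, and so $W=kv$. Thus $L$ fixes $v$ and $[Y,L]<Y$. This is impossible, since $L$ is perfect and the multiplier of $\bar L$ has odd order.

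The last assertion follows because the $T$-chief factors of $S/[S,T_0]$ are finite.
\end{proof}

\begin{lemma}\label{lem:pushing}
Let $L$ be a rank one subgroup over $R$. Suppose that some local subgroup contains $L$ and almost contains $R$, and that $R$ is full in every such local subgroup. Put $N=\cN(R)$ and replace $R$ by $R^*\trianglelefteq N$. Then:
\begin{enumerate}
\item $O_2(L)\neq1$.
\item Every element of $N$ which centralises a subgroup of finite index in $T_L$ normalises $L$. Moreover $R$ normalises $L$ and is a Sylow $2$-subgroup of $LR$, and $LR/O_2(LR)\cong\bar L$.
\item Some local subgroup contains $L$ and almost contains $N$. In particular $R$ is full in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a local subgroup \emph{admissible} if it contains $L$ and almost contains $R$.

(1) Suppose that $O_2(L)=1$. By Lemma~\ref{lem:standard}, $L$ is a component of every admissible subgroup. In particular $C(L)$ has even order. Let $t\in C(L)$ be an involution and $H=C(t)$. We show that $L$ is a component of $H$, contrary to Theorem~\ref{th:terminal}. We have $R_0=S_L\times Q$, where $Q=O_2(LR_0)$. If $Q$ is finite, then $H$ is admissible and we are done.

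Let $Q$ be infinite. As $\cN(Q)$ is admissible, $Q$ is full in $C(L)\cap\cN(Q)$, hence in $C(L)$. After conjugating $t$ in $C(L)$, there is a unipotent $Q_1\leq C(L)$ with $t\in Q_1\simeq Q$. Let $Z_i$ be the first infinite term of the upper central series of $Q_1$. Put $X=O_2(H)H^+$ and $Z=Z_i\cap X$. As $[Z_i,Q_1]$ is finite, $Z$ has finite index in $Z_i$ by Lemma~\ref{lem:structure}(2). So $\cN(Z)$ is admissible. Since $L\leq H^+$, it follows that $L$ is a component of $C_X(Z)$.

In particular $L$ centralises $C_{O_2(X)}(Z)$, and hence $O_2(X)$ by the $P\times Q$-lemma. So $L$ lies in the product of the components of $X$. The group $Z\leq X$ induces inner automorphisms on each such component $K$. By the Borel--Tits theorem, $C_K(Z)$ has no component unless $Z$ centralises $K$. Thus $L$ is a component of $X$, and so of $H$.

(2) Write $S=S_L$. By Lemma~\ref{lem:connected}, $S\leq R$. Any small enough subgroup $T_0$ of finite index in $T_L$ satisfies $[R,T_0]\leq R_0$. Then $[R,T_0]=[R,T_0,T_0]\leq S$, and Lemma~\ref{lem:connected} gives
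$$S=[R,T_0],\qquad R=S\,C_R(T_0).$$
So $C_N(T_0)$ normalises $S$. We claim that it normalises a non-trivial normal $2$-subgroup $W$ of $L$. By (1) and Theorem~\ref{th:CGT} applied to $L$, we may assume that $L$ is a block. We then take $W=V=O_2(L)$.

Identify $T_L$ with $\mathbb F_q^\times$, where $q=2^n$. An element $\mu$ acts as $\mu^2$ on $S/V$, and as $\mu^{-1}$ on the only non-trivial composition factor of $V/[V,S]$. Both modules are irreducible for $T_0$. They are not isomorphic: otherwise $\mu^{2^j+1}=1$ on $T_0$ for some $0\leq j\leq n/2$, and $|T_0|\leq\sqrt q+1$. If $x\in C_N(T_0)$ and $V^x\neq V$, then $S/V$ would be a $T_0$-quotient of $V^x/[V^x,S]\cong V/[V,S]$. This proves the claim.

So some admissible $H\geq N(W)$ contains $C_N(T_0)$. For $x\in C_N(T_0)$ the groups $L$ and $L^x$ belong to $\cL_H(R)$ and both contain $T_0$. Hence $L^x=L$. Finally, $C_R(T_0)$ acts trivially on $\bar L$, because an automorphism of $\bar L$ which normalises $\bar S$ and centralises $\bar T_0$ is diagonal and so has odd order.

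(3) It suffices to find $1\neq W\leq R$ normalised by $L$ and by a subgroup of finite index in $N$. Then $R$ is full in $N$, hence in $G$ by Lemma~\ref{lem:normaliser}(4). By Theorem~\ref{th:CGT} applied to $LR$, we may assume that $L$ is a block. Put $V=O_2(L)$ and $Q=O_2(LR)=C_R(V)$. Then $|R:Q|=q$, and $|V:C_V(a)|\geq q$ for $a\in R\setminus Q$. Since $[Q,L]\leq V\leq\Omega_1(Z(Q))$, the group $L$ centralises $\Phi(Q)$.

Form a graph on the $N$-conjugates of $V$, joining two of them if they do not commute. If there is no edge, then $V\leq\gen{V^N}\leq Q$ and we take $W=\gen{V^N}$. Otherwise every vertex has a neighbour. Vertices from different connected components then give a chain of centralisers with indices at least $q$, so there are only finitely many connected components.

Let $V^x$ be a neighbour of $V$, and put $D=Q\cap Q^x$. The index estimates give $R=VQ^x=V^xQ$. Hence $Q=VD$ and $Q^x=V^xD$, and so $\Phi(Q)=\Phi(D)=\Phi(Q^x)$. Thus the stabiliser of the connected component of $V$ normalises $\Phi(Q)$. If $\Phi(Q)\neq1$ we take $W=\Phi(Q)$.

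If $\Phi(Q)=1$, then $R=QQ^x$, and no element of $Q\setminus D$ commutes with an element of $Q^x\setminus D$. So all involutions of $R$ lie in $Q\cup Q^x$. Then $|N:N_N(Q)|\leq2$, and we take $W=Q$.
\end{proof}

\begin{lemma}\label{lem:even}
If $G$ has infinite $2$-rank, then $G$ is of Lie type.
\end{lemma}

\begin{proof}
Let $U=U^*$ be full in $G$ and put $B=\cN(U)$. Then $B$ contains the normaliser of a Sylow $2$-subgroup. Let $\cL$ be the union of the sets $\cL_H(U)$, over all local $H$ with $U\ls H$. Lemma~\ref{lem:pushing} applies to each member of $\cL$. So $\cL$ consists of the perfect $U$-invariant groups $L\not\leq B$ such that $U$ is Sylow in $LU$, $O_2(L)\neq1$, and $\bar L$ is a Bender group. In particular $\cL$ is internal.

Put $M=\gen\cL B$. By \eqref{eq:frattini}, $M$ contains every local subgroup which almost contains $U$.

\begin{claim}
If $M<G$, then $M$ is strongly embedded.
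\end{claim}

\begin{proofclaim}
We show that every local $H$ such that $H\cap M$ has infinite $2$-rank lies in $M$. Choose a counterexample $H$, and $R$ full in $H\cap M$, with $d(R)$ maximal. After conjugation in $M$ we have $R\simeq H\cap U$. This group has infinite index in $U$, as $H\not\leq M$. Since $H$ is closed, Lemma~\ref{lem:normaliser}(4) gives $d(U\cap\cN(R))>d(R)$. Hence $\cN(R)\leq M$.

Let $H_1\not\leq M$ be any local subgroup which almost contains $R$. By the maximality of $d(R)$, any unipotent subgroup of $H_1\cap M$ which almost contains $R$ is almost contained in $\hat R$, hence in $H$. So $R$ is full in $H_1\cap M$. As $\cN(R)\leq M$, it is full in $H_1$. In particular $R$ is full in $H$, and by \eqref{eq:frattini} some $L\in\cL_H(R)$ is not contained in $M$. Lemma~\ref{lem:pushing}(3) now shows that $R$ is full in $G$, a contradiction.

An involution $t\in M$ normalises an $M$-conjugate $U_1$ of $U$. It centralises a subgroup of finite index in the first infinite upper central term of $U_1\gen t$. So $C(t)\leq M$, and the claim follows.
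\end{proofclaim}

By Theorem~\ref{th:recognition}(1) we may assume that $M=G$. By simplicity $G=\gen\cL$, so $|\cL|\geq2$.

\begin{claim}
There is an abelian group $T\leq B$ of odd order which normalises every $L\in\cL$ and is generated by suitable choices of the groups $T_L$.
\end{claim}

\begin{proofclaim}
Let $L,L'\in\cL$. By Lemma~\ref{lem:pushing}(3), $L\in\cL_H(U)$ for a local $H$ with $B\ls H$. A subgroup of finite index in $H$ induces inner automorphisms on $H^+/O_2(H^+)$, and $B\cap H$ normalises $S^+$. So some $T_0$ of finite index in $T_{L'}$ acts on this quotient as a subgroup of the Borel subgroup. Then $[T_0,T_L]\leq L\cap S^+\leq U$.

By Hall's theorem in $UT_LT_0$, a $U$-conjugate of $T_L$ centralises $T_0$. It normalises $L'$ by Lemma~\ref{lem:pushing}(2), and it induces diagonal automorphisms on $\bar L'$. Hence $T_L$ normalises $L'$ and $[T_L,T_{L'}]\leq U$. Let $T$ be a complement to $U$ in $\gen{U,T_L:L\in\cL}$.
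\end{proofclaim}

Write $\cL=\{L_s:s\in I\}$, and put
$$B_0=UT,\quad P_s=L_sB_0,\quad Q_s=O_2(P_s),\quad H_0=N_{B_0}(T)=T\times C_U(T).$$
The group $P_s$ is $2$-transitive on $P_s/B_0$, and $T$ fixes exactly two points, with stabiliser $Q_sT$. So some $n_s\in N_{P_s}(T)$ interchanges these points. As $C_U(T)\leq Q_s$, the element $n_s$ normalises $H_0$. Put $N_0=\gen{H_0,n_s:s\in I}$. Then $B_0\cap N_0=H_0$ and $G=\gen{B_0,N_0}$. We denote the involution $n_sH_0$ by $s$, and write ${}^wU=wUw^{-1}$. For $s\neq t$ let $Q_{st}$ be the largest subgroup of $U$ normal in $P_{st}=\gen{P_s,P_t}$.

\begin{claim}\label{cl:ranktwo}
For $s\neq t$ there is $m=m_{st}=m_{ts}\geq2$ such that:
\begin{enumerate}[(a)]
\item $(st)^m=1$;
\item if $Y\leq U$ is $T$-invariant and $U=Q_sY=Q_tY$, then $U=Q_{st}Y$;
\item $U=Q_s(U\cap{}^wU)$ for each alternating word $w=tst\cdots$ of length less than~$m$.
\end{enumerate}
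\end{claim}

\begin{proofclaim}
These statements hold in a group of Lie rank $2$ over a large field, and in a central product of two Bender groups. For (b), note that the Frattini quotient of the Sylow subgroup is then the sum of two non-isomorphic irreducible modules for the Cartan subgroup, one for each simple root.

Suppose first that $Q_{st}\neq1$. Then $P_{st}$ lies in a local $H$, and $L_s,L_t\in\cL_H(U)$. So for $K=\gen{L_s,L_t}$ the quotient $K/O_2(K)$ is a group of the kind just described. We have $O_2(K)=[O_2(K),L_s][O_2(K),L_t]\leq U$, so $U\cap K$ is Sylow in $K$. Moreover $U=(U\cap K)C_U(T_{L_s}T_{L_t})$. The second factor centralises a Cartan subgroup of $K/O_2(K)$ and normalises its Borel subgroup, so it acts trivially. For the same reason $T$ acts by diagonal automorphisms. Thus $U/Q_{st}$ is a Sylow $2$-subgroup of $K/O_2(K)$, and (a)--(c) follow.

Now let $Q_{st}=1$. The group $Z_0=C_T(U)$ centralises $\bar L_s$ and $O_2(L_s)$, hence $L_s$. By symmetry it is central in $P_{st}$. Every normal subgroup of $B_0$ of odd order lies in $Z_0$. So $Z_0$ is the core of $B_0$ in $P_{st}$. As $L_s$ does not centralise $Q_s$ by Lemma~\ref{lem:pushing}(1), we also get $C_{P_s}(Q_s)\leq Q_sZ_0$, and likewise for $t$. Hence Theorem~\ref{th:DS} applies to $P_s/Z_0$ and $P_t/Z_0$. Let $2m$ be the order of the Weyl group of the resulting group $X_0$.

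So $U$ is a product of $m$ root groups. The element $s$ permutes those other than the simple root group $U_s$ as it does in $X_0$, and similarly for $t$. This gives (b) and (c). It also gives ${}^wU_r=U_s$, where $w=tst\cdots$ has length $m-1$, and $r=s$ or $r=t$ according as $m$ is even or odd. For (a) we must show that $s=wrw^{-1}$.

Let $X$ be the highest root group, so that $\Omega_1(X)\leq Z(U)$. As the field is large, there is $y\in T$ with $C_U(y)=X$. The local subgroup $H=\cN(\Omega_1(X))$ contains $B_0$ and $\widetilde N_G(X)$. The element $y$ acts as a diagonal automorphism on $H^+/O_2(H^+)$, so its centraliser in $\theta_2(H)S^+$ is Sylow in its centraliser in $\theta_2(H)H^+$. By Lemma~\ref{lem:structure}(2), $X$ is full in $C_H(y)$. Then $X^*\simeq X$ and $\cN(X)=\widetilde N_G(X)\leq H$. So $X$ is full in $C(y)$.

The group $X$ is conjugate under $\gen{s,t}$ to a simple root group, which by symmetry we take to be $U_s$. So $U_s$ is full in $C(y')$ for some $1\neq y'\in C_T(U_s)$. Let $K_s\leq L_s$ and $K_r\leq L_r$ be the $T$-invariant Levi complements. Both $K_s$ and ${}^wK_r$ are Bender groups with Sylow $2$-subgroup $U_s$, so $y'$ centralises both. By Lemma~\ref{lem:standard} they are components of $C(y')$, hence equal. Since $N_{K_s}(T)/(K_s\cap T)$ has order $2$, we get $s=wrw^{-1}$.
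\end{proofclaim}

We conclude with Niles' argument \cite{Niles}. The Coxeter group with matrix $(m_{st})$ maps onto $N_0/H_0$. Let $\ell$ be its length function. We show by induction on $\ell(w)$ that
\begin{equation}\label{eq:BN}
U=Q_s(U\cap{}^wU)\quad\text{whenever }\ell(sw)>\ell(w).
\end{equation}
For $w\neq1$ choose $t$ with $\ell(tw)<\ell(w)$. Write $w=w_1w_2$, where $w_1\in\gen{s,t}$ and $w_2$ is shortest in $\gen{s,t}w$. By induction and (b), $U=Q_{st}(U\cap{}^{w_2}U)$. Conjugating by $w_1$ gives $U\cap{}^{w_1}U\leq Q_{st}(U\cap{}^wU)$. As $\ell(sw_1)>\ell(w_1)$, part (c) yields \eqref{eq:BN}.

If $\ell(sw)>\ell(w)$, then \eqref{eq:BN} gives $sB_0w\subseteq B_0swB_0$. Otherwise we apply this to $sw$ and use $P_s=B_0\cup B_0sB_0$, obtaining $sB_0w\subseteq B_0wB_0\cup B_0swB_0$. So $(B_0,N_0)$ is a BN-pair of rank $|\cL|\geq2$, and Theorem~\ref{th:recognition}(2) applies.
\end{proof}

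\subsection{The identification lemma for finite $2$-rank}

\begin{lemma}\label{lem:odd}
If $G$ has finite $2$-rank, then $G$ is of Lie type.
\end{lemma}

\begin{proof}
Suppose not, and let $S$ be a Sylow $2$-subgroup. By Theorem~\ref{th:recognition}(3) and Fact~\ref{fact:pgroups}, $r(S)$ is finite and at least $5$, and $S$ has a normal elementary abelian subgroup $A$ of order $8$. Centralisers of involutions are infinite by the Brauer--Fowler theorem.

The group $S$ lies in a proper closed subgroup, so it is soluble. If an involution $v$ acts on an abelian section $D$ of $S$, then $|H^1(\gen v,D)|\leq2^{r(S)}$. By induction on the derived length, each subgroup of $S$ has finitely many classes of involutions, and hence so has each subgroup of $G$. Applied to the involutions in a coset $Kv$, this shows:
\begin{equation}\label{eq:cover}
C_H(v)K/K\text{ has finite index in }C_{H/K}(v)
\end{equation}
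whenever an involution $v\in G$ normalises $K\trianglelefteq H\leq G$.

For a proper closed $H$, let $\bL(H)$ be the last derived term of the preimage of the product of all simple factors. It contains every perfect subgroup of $H$ without proper subgroups of finite index. It centralises the $2$-chief factors of $H$, since these are finite. So $\bL(H)$ is a product of $2$-components $L$, which we call the \emph{Lie components} of $H$. In this subsection $\bar L=L/O(L)$. This group is of Lie type over an infinite field of odd order. We abbreviate $\bL(C(t))$ to $\bL(t)$.

\begin{claim}\label{cl:types}
If $L$ is a Lie component of a proper closed subgroup, then $\bar L$ is $\PSL_2(q)$ or $\Ree(q)$.
\end{claim}

\begin{proofclaim}
Otherwise $\bar L$ contains an infinite $\SL_2(q)$. An involution $y\in L$ which maps to its centre satisfies $y\in\bL(y)$. So some Lie component $K$ of $C(y)$ contains an involution $z$ which is central modulo $O(K)$. The group $C_{\bL(y)}(z)^\infty$ contains $y$ and lies in $\bL(z)$. Hence $y$ normalises every Lie component of $C(z)$. It follows that the $2$-component $C_K(z)^\infty$ of $C(\gen{y,z})$ lies in one of them. It contains $z$, so Theorem~\ref{th:recognition}(5) gives a contradiction.
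\end{proofclaim}

We recall the centralisers of involutory automorphisms of these groups. On $\PSL_2(q)$ such an automorphism either lies in $\PGL_2(q)$ and has dihedral centraliser, or is a field automorphism with centraliser $\PGL_2(\sqrt q)$. On $\Ree(q)$ it is inner, with centraliser $2\times\PSL_2(q)$.

\begin{claim}\label{cl:generation}
Let $V\leq G$ be a four-group. Let $H$ be a soluble $V$-invariant subgroup, or a proper closed subgroup containing $V$. If $C_H(v)\ls X$ for all $v\in V^\#$, then $H\ls X$.
\end{claim}

\begin{proofclaim}
By \eqref{eq:cover} it suffices to prove this for the infinite factors of a finite $V$-invariant normal series. Let $V^\#=\{v_1,v_2,v_3\}$. In an abelian factor $D$ we have
$$2a=(1+v_1)a+(1+v_2)a-v_1(1+v_3)a,$$
and $D/2D$ is finite.

It remains to treat the product of a $V$-orbit of simple factors. Let $K$ be one of them. If $K^v\neq K$, then $X$ contains the diagonal $D_v=C_{KK^v}(v)$. For an orbit of length $4$ we have $K=[D_{v_1},D_{v_2}]\leq X$. For an orbit of length $2$, the group $X\cap K$ is non-trivial and normalised by a diagonal, so again $K\leq X$.

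Suppose that $V$ normalises $K$. We may assume that it acts faithfully. If $K=\Ree(q)$, then $C_K(v)$ is the only maximal subgroup containing $C_K(v)'$, so $K\leq X$. If $K=\PSL_2(q)$, then some $v$ acts as an element of $\PGL_2(q)$, so $X$ almost contains a maximal torus. By Dickson's list, if $X\cap K$ is proper then it lies in a Borel subgroup or in the normaliser of that torus. It is then soluble, so $V\leq\PGL_2(q)$. But then $X$ almost contains three distinct tori, no two of which lie in a common Borel subgroup. Hence $K\leq X$.
\end{proofclaim}

\begin{claim}\label{cl:uniqueness}
Let $E$ be an elementary abelian $2$-subgroup of rank at least $3$, and let $X$ be a proper closed subgroup. Then $X$ does not almost contain $C(v)$ for all involutions $v$ of a four-group $V\leq E$. Nor does it almost contain $C(F)$ for all hyperplanes $F$ of $E$.
\end{claim}

\begin{proofclaim}
By repeated use of Claim~\ref{cl:generation}, the second assertion follows from the first. Suppose that the first fails, with $E\leq S$. Let $\mathcal I$ be the set of involutions $t$ with $C(t)\ls X$. By Claim~\ref{cl:generation}, if $\mathcal I$ contains the involutions of a four-group, then it contains every involution centralising that group. Let $A_0\leq A$ be a four-group normal in $S$. We have $|C_E(A_0)|\geq4$, and $|C_A(t)|\geq4$ for every involution $t\in S$. So $\mathcal I$ contains in turn $E^\#$, $A_0^\#$, $A^\#$, and all involutions of $S$.

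For a four-group $V\leq S$, let $X_V$ be a closed subgroup almost containing the three groups $C(v)$, with $d(X_V)$ minimal. It is infinite, proper, and unique up to commensurability. So $M=\cN(X_{A_0})$ is proper and contains $S$. The previous paragraph, applied to $X_{A_0}$, gives $X_V\ls X_{A_0}\leq M$. Claim~\ref{cl:generation} gives $M\ls X_V$. Thus all the $X_V$ are commensurable, and $N(P)\leq M$ for every $P\leq S$ of rank at least $2$. This contradicts Theorem~\ref{th:core}.
\end{proofclaim}

\begin{claim}\label{cl:prank}
For every involution $t$ and every $p$, the group $\Rad(C(t))$ has finite $p$-rank.
\end{claim}

\begin{proofclaim}
We may take $p$ odd. Write $\theta(t)=\theta_p(C(t))$. By Lemma~\ref{lem:structure}(2) we must show that it is finite. First, if $e$ is an involution in a proper closed $H$, then
\begin{equation}\label{eq:balance}
\theta(e)\cap H\ls\theta_p(H).
\end{equation}
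Indeed, $\theta(e)\cap H$ is normal in $C_H(e)$. By \eqref{eq:cover}, the image of $C_H(e)$ in $H/\Rad(H)$ is, up to finite index, a finite direct product of simple groups and cyclic groups. So $\theta(e)\cap H\ls\Rad(H)$, and Lemma~\ref{lem:structure}(2) applies.

Suppose that $\theta(t)$ is infinite, with $t\in S$. As $|C_A(t)|\geq4$, coprime action and \eqref{eq:balance} show that $\theta(e)$ is infinite for some $e\in A^\#$. Call an $A$-invariant $p$-unipotent group $X$ a \emph{signalizer} if $C_X(e)\ls\theta(e)$ for all $e\in A^\#$. Each $\theta(e)$ is a signalizer by \eqref{eq:balance}.

Let $Y$ be $A$-invariant and $p$-unipotent. For a four-group $F\leq A$ put $I_F=Y\cap\bigcap_{e\in F^\#}\theta(e)$, and let $\Theta(Y)$ be generated by the $I_F$. By Claim~\ref{cl:generation}, $\Theta(Y)$ almost contains every signalizer $X\ls Y$. We check that it is itself a signalizer. Let $(\gamma_i)$ be its lower central series, which has finite length. For $i\geq2$, the group $\gamma_i/\gamma_{i+1}$ is generated by the images of commutators $[a,b]$ with $a\in C_{\gamma_{i-1}}(F')$ and $b\in I_F$, for four-groups $F,F'\leq A$. Such a commutator lies in $\theta(e)$, where $1\neq e\in F\cap F'$. So every factor $\gamma_i/\gamma_{i+1}$ is the sum of the images of the groups $\gamma_i\cap\theta(e)$. For $f\in A^\#$, the fixed points of $f$ in this factor are then the sum of the images of the groups $\gamma_i\cap\theta(e)\cap C(f)$. Each of these is almost contained in $\theta(f)$, as required.

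Order the signalizers by $\ls$. If $X$ is an infinite signalizer, then $\Theta(X^*)$ lies above every signalizer which is almost contained in $\hat X$. So each signalizer lies below a maximal one. It also follows that, if $D=X_1\cap X_2$ is infinite with $X_1,X_2$ maximal, then any signalizer strictly above $D$ has larger $d$.

Suppose that there is such a pair with $X_1\not\simeq X_2$, and choose it with $d(D)$ maximal. Put $H=\cN(D)$. By Lemma~\ref{lem:normaliser}(4), both $X_i\cap H$ lie strictly above $D$. By \eqref{eq:balance} and Claim~\ref{cl:generation}, both are almost contained in $\theta_p(H)$. So both lie below a maximal signalizer $X_3$ above $\Theta(\theta_p(H))$. The choice of $D$ gives $X_1\simeq X_3\simeq X_2$, a contradiction.

Any infinite signalizer has infinitely many fixed points for some four-group in $A$, and two such four-groups intersect non-trivially. So any two maximal signalizers have infinite intersection with a common $\theta(e)$. Hence there is just one maximal signalizer $X$ up to commensurability, and $C_X(e)\simeq\theta(e)$ for $e\in A^\#$. If $g$ centralises a four-group $F\leq A$, then $X^g$ almost contains $C_X(e)$ for all $e\in F^\#$. So $X^g\simeq X$ by Claim~\ref{cl:generation}. Now $\cN(X)$ contradicts Claim~\ref{cl:uniqueness}.
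\end{proofclaim}

\begin{claim}\label{cl:pi}
There is a finite set $\pi\ni2$ of standard primes with the following property. For each involution $t$, put $W(t)=O_{\pi'}(C(t))$. Then $C(t)/W(t)\bL(t)$ is a $\pi$-group, and $\Lambda(t)=\bL(t)W(t)/W(t)$ is a direct product of simple groups.
\end{claim}

\begin{proofclaim}
There are finitely many classes of involutions. So it suffices to show, for one $H=C(t)$, that every large enough $\pi$ works. By icc$^0$, the finite orbits of $H$ on its abelian factors have size at most some finite $m$. Let $\pi$ contain $2$, the primes up to $m$, and those dividing $|H:\Rad(H)\bL(H)|$.

Let $D$ be the $p$-part of an abelian factor, where $p\in\pi$. By Claim~\ref{cl:prank}, $\Omega_1(D)$ is finite. So every $\pi'$-element centralises $\Omega_1(D)$, and hence $D$. Let $Y$ be generated by the $\pi'$-elements of $H$. Then $Y\cap\Rad(H)$ has a normal Hall $\pi'$-subgroup $W$, and is hypercentral in $Y$ modulo $W$. By Zsigmondy's theorem no simple factor is a $\pi$-group, so $\bL(H)\leq Y$. Hence $Y=W\bL(H)$, and $Y/W$ is a perfect central extension of the product of the simple factors. Its centre is trivial by Claim~\ref{cl:types}, and $W=W(t)$.
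\end{proofclaim}

\begin{claim}\label{cl:exists}
$\bL(t)\neq1$ for some involution $t$.
\end{claim}

\begin{proofclaim}
Otherwise $W$ is a signalizer functor on $A$. For any four-group $F\leq A$, its completion is generated by the $W(e)$ with $e\in F^\#$, so is normalised by $C(F)$. By Lemma~\ref{lem:normaliser}(2) and Claim~\ref{cl:uniqueness} the completion is trivial. So $H=C(e)$ is a soluble-by-finite $\pi$-group for each $e\in A^\#$.

We show that $H$ is abelian-by-finite. The group $Z=\widetilde Z(H)$ is internal by icc$^0$. By Claim~\ref{cl:prank} it is generated by finitely many elements, so $H_0=C_H(Z)$ has finite index in $H$. Suppose that $H/Z$ is infinite. Then $H_0Z/Z$ contains a non-trivial elementary abelian $p$-subgroup normal in $H/Z$, which is finite by Claim~\ref{cl:prank}. Let $x\in H_0\setminus Z$ map into it. On the subgroup $C_{H_0}(xZ)$, which has finite index, $h\mapsto[x,h]$ is a homomorphism into $Z\cap H_0$. Its image is finite, since $[x,h]^p=[x^p,h]=1$. So $x\in Z$, a contradiction. Thus $Z\cap H_0$ is abelian of finite index.

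By Claim~\ref{cl:generation}, $C(V)$ is infinite for some four-group $V\leq A$. So some $x\neq1$ lies in an abelian subgroup of finite index of $C(v)$ for each $v\in V^\#$. Then $C(x)$ contradicts Claim~\ref{cl:uniqueness}.
\end{proofclaim}

\begin{claim}\label{cl:B}
If $E$ is elementary abelian of order $16$ and $a\in E^\#$, then $\bL(a)$ is a direct product of simple groups.
\end{claim}

\begin{proofclaim}
Let $e\in E^\#$. The image of $C_{W(a)}(e)$ in $C(e)/W(e)$ is a normal subgroup of odd order of $C_{\Lambda(e)}(a)$. So it lies in the product of the cyclic groups $O(C_K(a))$, where $K$ runs over the factors $\PSL_2(q)$ of $\Lambda(e)$ on which $a$ acts as an involution of $\PGL_2(q)$. For a four-group $V\leq E$ put $\Delta(V)=\bigcap_{v\in V^\#}W(v)$. A four-group in $\PGL_2(q)$ is self-centralising, so
$$\Delta(V)\cap C(e)\leq W(e).$$

Hence $e\gen a\mapsto\Delta(\gen{a,e})$ is a signalizer functor for the action of $E/\gen a$ on $W(a)$. Its completion $\psi(a)$ satisfies $C_{\psi(a)}(e)=\Delta(\gen{a,e})\leq\psi(e)$ for $e\neq a$. So $\psi$ is a signalizer functor on $E$, and its completion $\Psi$ satisfies $C_\Psi(V)=\Delta(V)$. For a hyperplane $F$ we have $\Psi=\gen{\Delta(V):V\leq F}$, so $C(F)$ normalises $\Psi$. By Claim~\ref{cl:uniqueness}, $\Psi=1$. Thus every $\Delta(V)$ is trivial.

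Let $e\neq a$ and $X=C_{W(a)}(e)$. A subgroup of finite index in $C(e)$ induces inner automorphisms on $\Lambda(e)$, and similarly for $ae$. By the first paragraph, some $Y$ of finite index in $C(\gen{a,e})$ centralises the images of $X$ in $\Lambda(e)$ and in $\Lambda(ae)$. Then $[X,Y]\leq\Delta(\gen{a,e})=1$.

If $F\ni a$ is a hyperplane, then $W(a)$ is generated by the $C_{W(a)}(e)$ with $e\in F\setminus\gen a$. So $C(F)\ls C(W(a))$. By Claim~\ref{cl:generation}, $C(a)\ls C(W(a))$. Therefore $\bL(a)$ centralises $W(a)$, and it is a perfect central extension of $\Lambda(a)$ with kernel of odd order. That kernel is trivial, as the multipliers involved have order at most $2$.
\end{proofclaim}

\begin{claim}\label{cl:one}
For each involution $u$, the group $C(u)$ has at most one Lie component $L_u$. Suppose that $L_u$ exists, and that $\bar L_b\cong\bar L_u$ for every involution $b\in C(u)$ centralising $\bar L_u$. Then $C_{C(u)}(\bar L_u)$ has cyclic Sylow $2$-subgroups.
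\end{claim}

\begin{proofclaim}
Let $J$ be a Lie component of $C(u)$. Let $B\ni u$ be a non-cyclic elementary abelian $2$-group which normalises $J$ and centralises $\bar J$. Then $B$ centralises a four-group in $J$, so Claim~\ref{cl:B} applies to each $b\in B^\#$. In particular $J$ is simple and is a component of $C_{\bL(b)}(u)$. Let $J_b$ be the normal closure of $J$ in $\bL(b)$. Then either $J_b=J$, or one of the following holds:
\begin{equation}\label{eq:pump}
J_b\cong J\times J;\qquad J\cong\PSL_2(q)\ \text{ and }\ J_b\cong\PSL_2(q^2)\text{ or }\Ree(q).
\end{equation}
In these cases $C_{\Aut(J_b)}(J)$ has order $2$ and is induced by $u$. Since $C(b)\ls N(J_b)$, Lemma~\ref{lem:normaliser}(2) and Claim~\ref{cl:uniqueness} show that $b\mapsto J_b$ is not constant on the involutions of any four-group in $B$.

If $C(u)$ has a second Lie component, we can take $|B|=8$. Choose $b$ with $J_b\neq J$. Then $B_1=C_B(J_b)$ is a four-group. For $c\in B_1^\#$ we have $J_b\leq\bL(c)$, whence $J_b\leq J_c$. Now $b$ acts on $J_c$ either trivially or as $u$. It centralises $J_b$ while $u$ does not, so it acts trivially. Hence $J_c\leq J_b$. So $J_c=J_b$ for all $c\in B_1^\#$, a contradiction.

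Under the second hypothesis $J_b=J$ for all $b$, so no group $B$ exists. Then $u$ is the only involution of $C_{C(u)}(\bar L_u)$, and this group is tightly embedded. Its Sylow $2$-subgroups are cyclic by Theorem~\ref{th:recognition}(4).
\end{proofclaim}

Suppose that $a$ and $b$ are commuting involutions and $C(\gen{a,b})$ has a Lie component $J$. Then $J$ is unique and lies in $L_b$. Either $\bar L_b\cong\bar J$, or $\bar J$ and $\bar L_b$ are as in the second case of \eqref{eq:pump}.

Using Claim~\ref{cl:exists}, choose an involution $t$ with $|\bar L_t|$ maximal, and such that $T=C_S(t)$ is Sylow in $C(t)$. Put $D=T\cap L_t$ and $Q=C_T(\bar L_t)$. By Claim~\ref{cl:one}, $Q$ is cyclic.

\begin{claim}
$\bar L_t\cong\PSL_2(q)$ for some $q$.
\end{claim}

\begin{proofclaim}
Suppose that $\bar L_t\cong\Ree(q)$. Then $T=Q\times D$, with $D$ elementary abelian of order $8$. As $r(T)=4$, we have $T<S$. So $\gen t$ is not characteristic in $T$, which forces $Q=\gen t$. An involution $z\in Z(S)$ lies in $T\setminus Q$, so $C(\gen{t,z})$ has a Lie component $J$ with $\bar J\cong\PSL_2(q)$. Put $Q_z=C_S(\bar L_z)$.

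If $\bar L_z$ is $\Ree(q)$ or $\PSL_2(q^2)$, then $Q_z$ is cyclic by Claim~\ref{cl:one} and the choice of $t$, since $|\PSL_2(q^4)|>|\Ree(q)|$. Then $r(S)\leq1+3$. If $\bar L_z\cong\PSL_2(q)$, then $S/Q_z$ is dihedral, as $q$ is not a square. Moreover $C_{Q_z}(t)=C_T(\bar J)=\gen{t,z}$, so $r(Q_z)\leq2$ by Fact~\ref{fact:pgroups}(4). In each case $r(S)\leq4$, a contradiction.
\end{proofclaim}

Call an involution $e$ \emph{large} if $\bar L_e\cong\PSL_2(q)$. Suppose that a large $e$ lies in an elementary abelian group $E$ of order $16$. By Claims~\ref{cl:B} and~\ref{cl:one}, $L_e$ is simple and $E/\gen e$ acts faithfully on it. So $q=q_0^2$, and the elements acting as members of $\PGL_2(q)$ form a hyperplane $E_e$ of $E$. For $e'\in E\setminus\gen e$ we have $e'\notin E_e$ exactly when $C(\gen{e,e'})$ has a Lie component. If $e'$ is also large, this condition is symmetric in $e$ and $e'$.

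\begin{claim}\label{cl:field}
Let $u$ be large, and let an involution $f\in C(u)$ induce a field automorphism on $\bar L_u$. Then $f$ is not large, and $u$ centralises $\bar L_f$.
\end{claim}

\begin{proofclaim}
The Lie component $J$ of $C(\gen{u,f})$ is of type $\PSL_2(q_0)$. As $|\Ree(q_0)|>|\PSL_2(q)|$, it suffices to show that $f$ is not large. Suppose that it is. Take a four-group $V\leq J$ and put $E=\gen{u,f}\times V$. Then $E_u=\gen uV$ and $E_f=\gen fV$.

Let $e\in E$ be large, and let $F\neq E_e$ be a hyperplane containing $e$. Put $n_e(F)=\frac12|C_{L_e}(F)|\in\{q_0-1,q_0+1\}$. These numbers have two properties.
\begin{enumerate}[(i)]
\item If $e'\in F\setminus E_e$ is large, then $n_e(F)=n_{e'}(F)$. Indeed, both are the order of the centraliser of $F$ in the Lie component of $C(\gen{e,e'})$.
\item If $F'\neq F$ is another such hyperplane and $F\cap F'\leq E_e$, then $n_e(F)\neq n_e(F')$. Indeed, write $F=\gen{e,i,x}$ and $F'=\gen{e,i,xj}$, where $E_e=\gen{e,i,j}$. Let $C$ be the cyclic subgroup of order $q-1$ in the centraliser of $i$ in $\PGL_2(q)$. Then $x$ acts on $C$ as the power $\pm q_0$, and $n_e(F)=|C_C(x)|$. Since $j$ inverts $C$, the element $xj$ acts with the opposite sign.
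\end{enumerate}

For $v\in V^\#$, the involution $c_v=ufv$ lies outside $E_u$ and $E_f$. So $L_{c_v}$ contains the groups $C_{L_u}(c_v)'$ and $C_{L_f}(c_v)'$, both isomorphic to $\PSL_2(q_0)$. They are distinct, since otherwise they would equal $J$, which $c_v$ does not centralise. Hence $c_v$ is large. By symmetry $u,f\notin E_{c_v}$, so $uf$ and $v$ lie in $E_{c_v}$.

Suppose that $V\leq E_c$ for some $c=c_v$. Take $v'\in V\setminus\gen v$ and consider the cyclic sequence of hyperplanes
$$\gen{u,f,v'},\quad\gen{u,c,v'},\quad\gen{f,c,v'}.$$
Otherwise, the five large involutions $u,f,c_v$ $(v\in V^\#)$, say $a_1,\dots,a_5$, satisfy $a_i\notin E_{a_j}$ for $i\neq j$. They generate $E$ and have product $1$. In this case put $F_{ijk}=\gen{a_i,a_j,a_k}$ and consider the cyclic sequence
$$F_{123},\quad F_{345},\quad F_{512},\quad F_{234},\quad F_{451}.$$
Here $F_{123}\cap F_{345}=\gen{a_3,a_1a_2}\leq E_{a_3}$, and similarly for the other consecutive pairs.

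In both cases (i) attaches a single number to each hyperplane, computed from any of its displayed large generators. By (ii), consecutive hyperplanes receive different numbers. There are only two possible values and the cycle has odd length, a contradiction.
\end{proofclaim}

We have $r(T)\leq r(Q)+r(T/Q)\leq4$, so $T<S$. Choose $g\in N_S(T)\setminus T$ with $g^2\in T$. Then $s=t^g\neq t$ is a large involution in $Z(T)$. By Claim~\ref{cl:field} it acts on $\bar L_t$ as an involution of $\PGL_2(q)$. So $C(\gen{s,t})$ has no Lie component.

Suppose that $T$ has rank $4$. Then $s$ and $t$ lie in an elementary abelian group $E$ of order $16$, and we can choose $f\in E\setminus(E_s\cup E_t)$. By Claim~\ref{cl:field}, both $s$ and $t$ centralise $L_f$, which is impossible. So $T$ has rank $3$. In particular no involution of $T$ induces a field automorphism on $\bar L_t$. All involutions of $T$ therefore lie in the subgroup $T_1$ of elements acting as members of $\PGL_2(q)$.

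The group $T_1/Q$ is dihedral. Suppose that its order is at least $16$. The normal subgroup $C_A(t)$ of $T_1$ has order at least $4$, and its image in $T_1/Q$ has order at most $2$. So $t\in A$ and $|A|=|C_A(t)|=4$, which is false. Hence $|T_1/Q|\leq8$, and $q$ is not a fourth power. It follows that $T/Q$ is a four-group, dihedral of order $8$, semidihedral of order $16$, or of the form $D\times\gen\phi$ with $D$ dihedral of order $8$ and $\phi$ an involutory field automorphism. In each case the centraliser of $D$ in $T/Q$ is elementary abelian.

Suppose that $|Q|\geq4$. As $Q^g\cap Q=1$, we get $1\neq[Q^g,D]\leq Q^g\cap D$. So $D\cap Z(T)=\gen s$, and hence $D^g\cap Z(T)=\gen t$. The normal subgroup $D\cap D^g$ of $T$ is therefore trivial. Then $D\times D^g$ has rank $4$, a contradiction. Thus $Q=\gen t$.

Let $V\leq D$ be a four-group. In the first three cases for $T/Q$, the group $\gen t\times V$ is self-centralising in $S$, contrary to Fact~\ref{fact:pgroups}(3). In the last case $T=D\times P$, where $P$ is the preimage of $\gen\phi$. No involution induces $\phi$, so $P$ is cyclic of order $4$. Then $\gen t=\Phi(Z(T))$ is normalised by $g$. This final contradiction proves the lemma.
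\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first treat the groups $\Gamma$ interpretable in a fixed ultraproduct of finite groups with fine dimension, by induction on $\dim\Gamma$. We may assume that $\Gamma$ is infinite. If it has an infinite definable soluble normal subgroup, we apply induction to the quotient.

Otherwise $\widetilde Z(\Gamma)$ is finite, since the centraliser in it of $\widetilde Z(\Gamma)'$ is definable, nilpotent and of finite index. It contains every finite normal subgroup. A non-trivial abelian normal subgroup, containing $a\neq1$ say, yields the definable one $Z(C_\Gamma(a^\Gamma))$. So the quotient of $\Gamma$ by its largest finite soluble normal subgroup has no non-trivial abelian normal subgroup. We may therefore assume that $\Rad(\Gamma)=1$.

The internal socle of $\Gamma$ is now a direct product of non-abelian simple groups, and it has trivial centraliser. There are finitely many factors by \eqref{eq:product}. Let $G_1,\dots,G_k$ be the infinite ones, and let $N$ be their product. Each $G_j$ is a Chevalley group by Lemmas~\ref{lem:even} and~\ref{lem:odd}. By Fact~\ref{fact:chevalley}, $N$ is the square of a $\Gamma$-class and $G_j$ is the square of an $N$-class. So these groups are definable. The group $C_\Gamma(N)$ is finite, as it acts faithfully on the product of the finite factors.

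Suppose that $\Gamma/N$ is infinite. Then $\Gamma$ induces infinitely many field automorphisms on some $G_j$. We exclude this with a normal basis (compare \cite[Corollary 5.5]{Zou} for supersimple theories). Let $X$ be the centre of the highest root group of $G_j$. It is definable, and is the additive group of a field $F$. The elements of $N_\Gamma(X)$ which fix $1\in F$ induce an infinite interpretable group $Y$ of automorphisms of $F$. Let $\lambda$ generate an internal normal basis of $F$ over its prime field.

Fix a finite $n$ and distinct $\tau_1,\dots,\tau_n\in Y$. Let $D$ be the set of $(\sigma_1,\dots,\sigma_n)\in Y^n$ for which the $n^2$ elements $\tau_i\sigma_j$ are distinct. Each coordinate must avoid only finitely many values, given the previous ones. So $\dim D\geq n$. The definable map
$$D\to X^2,\qquad(\sigma_j)_j\mapsto\Big(\sum_j\sigma_j\lambda,\ \sum_j\tau_j\sigma_j\lambda\Big)$$
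is injective: the first sum determines the set of the $\sigma_j$, and the second then determines their order. So $\dim X^2\geq n$ for every $n$, which is absurd. This completes the induction.

Now let $\Gamma$ be as in the theorem. By the Keisler--Shelah theorem, some ultrapower $\Gamma^*$ is isomorphic as a group to an ultraproduct of finite groups. So the conclusion holds for $\Gamma^*$. Its radical is the unique soluble normal subgroup whose quotient has no non-trivial abelian normal subgroup. The preimage of $N$ is the unique subgroup of its index containing the radical. Hence both are definable without parameters. The finitely many simple normal subgroups $G_j$ of $N$ are then definable over $\Gamma$. The conclusion descends to $\Gamma$ by Fact~\ref{fact:chevalley}.
\end{proof}

\begin{remark}\label{rem:small}
The big Bruhat cell gives $\dim G_j\geq2\dim U+1$, where $U$ is the product of the positive root groups. So $\dim G_j\geq3$. Unless $G_j$ is $\PSL_2(F)$, the centre of $U$ is infinite and has infinite index, so $\dim G_j\geq5$. Hence, if $\dim\Gamma\leq4$ and $\Gamma$ is not soluble-by-finite, then $k=1$ and $G_1\cong\PSL_2(F)$. If moreover $\dim\Gamma=3$, then $\Rad(\Gamma)$ is finite, and so is $\widetilde Z(\Gamma)$. This is \cite[Theorem 1.1]{KW}.
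\end{remark}

We end with the case of definably simple groups.

\begin{corollary}[Without CFSG]\label{cor:main}
For a non-abelian definably simple pseudofinite group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is finite-dimensional with fine dimension.
\item The pure group $\Gamma$ is supersimple of finite SU-rank.
\item $\Gamma$ is a simple (twisted) Chevalley group over a pseudofinite field.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (1). A non-trivial radical would give a non-trivial definable abelian normal subgroup, so $\Rad(\Gamma)=1$. Theorem~\ref{th:main} then gives (3). That (3) implies (2) follows from the model theory of pseudofinite (difference) fields, see \cite[Chapter 5]{Ryten} and \cite[Section 4]{Macpherson}. Finally, finite SU-rank is a fine dimension.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} T. Alt\i nel, A. Borovik and G. Cherlin, \emph{Simple groups of finite Morley rank}, Amer. Math. Soc., 2008.

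\bibitem{A74} M. Aschbacher, Finite groups with a proper $2$-generated core, \emph{Trans. Amer. Math. Soc.} 197 (1974), 87--112.

\bibitem{A75} M. Aschbacher, On finite groups of component type, \emph{Illinois J. Math.} 19 (1975), 87--115.

\bibitem{A77} M. Aschbacher, A characterization of Chevalley groups over fields of odd order I, II, \emph{Ann. of Math.} 106 (1977), 353--468; correction, 111 (1980), 411--414.

\bibitem{A81} M. Aschbacher, A factorization theorem for $2$-constrained groups, \emph{Proc. London Math. Soc.} 43 (1981), 450--477.

\bibitem{Baumann} B. Baumann, \"Uber endliche Gruppen mit einer zu $L_2(2^n)$ isomorphen Faktorgruppe, \emph{Proc. Amer. Math. Soc.} 74 (1979), 215--222.

\bibitem{Baumslag} G. Baumslag, Wreath products and $p$-groups, \emph{Proc. Cambridge Philos. Soc.} 55 (1959), 224--231.

\bibitem{Bender} H. Bender, Transitive Gruppen gerader Ordnung, in denen jede Involution genau einen Punkt festl\"a\ss t, \emph{J. Algebra} 17 (1971), 527--554.

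\bibitem{Bombieri} E. Bombieri, Thompson's problem ($\sigma^2=3$), \emph{Invent. Math.} 58 (1980), 77--100.

\bibitem{BN} A. Borovik and A. Nesin, \emph{Groups of finite Morley rank}, Oxford Univ. Press, 1994.

\bibitem{BHS} D. Bundy, N. Hebbinghaus and B. Stellmacher, The local $C(G,T)$ theorem, \emph{J. Algebra} 300 (2006), 741--789.

\bibitem{DS} A. Delgado and B. Stellmacher, Weak $(B,N)$-pairs of rank $2$, in \emph{Groups and graphs: new results and methods}, Birkh\"auser, 1985.

\bibitem{EG} E. Ellers and N. Gordeev, On the conjectures of J. Thompson and O. Ore, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3657--3671.

\bibitem{EJMR} R. Elwes, E. Jaligot, D. Macpherson and M. Ryten, Groups in supersimple and pseudofinite theories, \emph{Proc. London Math. Soc.} 103 (2011), 1049--1082.

\bibitem{FS} P. Fong and G. Seitz, Groups with a $(B,N)$-pair of rank $2$, I, II, \emph{Invent. Math.} 21 (1973), 1--57; 24 (1974), 191--239.

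\bibitem{Goldschmidt} D. Goldschmidt, $2$-signalizer functors on finite groups, \emph{J. Algebra} 21 (1972), 321--340.

\bibitem{GH} D. Gorenstein and K. Harada, \emph{Finite groups whose $2$-subgroups are generated by at most $4$ elements}, Mem. Amer. Math. Soc. 147, 1974.

\bibitem{GLS3} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{GW} D. Gorenstein and J. Walter, Balance and generation in finite groups, \emph{J. Algebra} 33 (1975), 224--287.

\bibitem{GMS} R. Griess, D. Mason and G. Seitz, Bender groups as standard subgroups, \emph{Trans. Amer. Math. Soc.} 238 (1978), 179--211.

\bibitem{Harada} K. Harada, On finite groups having self-centralizing $2$-subgroups of small order, \emph{J. Algebra} 33 (1975), 144--160.

\bibitem{Harris} M. Harris, Finite groups containing an intrinsic $2$-component of Chevalley type over a field of odd order, \emph{Trans. Amer. Math. Soc.} 272 (1982), 1--65.

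\bibitem{HS} M. Harris and R. Solomon, Finite groups having an involution centralizer with a $2$-component of dihedral type, I, \emph{Illinois J. Math.} 21 (1977), 575--620.

\bibitem{Hempel} N. Hempel, Almost group theory, \emph{J. Algebra} 556 (2020), 169--224.

\bibitem{HK} N. Hempel and U. Karhum\"aki, Solvability of the radical in pseudo-finite groups with the DCC on centralizers up to finite index, arXiv:2605.03735.

\bibitem{KR} U. Karhum\"aki and N. Ramsey, Primitive pseudo-finite permutation groups of finite SU-rank, arXiv:2504.08501.

\bibitem{KW} U. Karhum\"aki and F. O. Wagner, Finite-dimensional pseudofinite groups of small dimension, without CFSG, \emph{Confluentes Math.} 17 (2025), 55--71; arXiv:2408.11484.

\bibitem{LN} V. Levchuk and Ya. Nuzhin, The structure of Ree groups, \emph{Algebra i Logika} 24 (1985), 26--41.

\bibitem{Macpherson} D. Macpherson, Model theory of finite and pseudofinite groups, \emph{Arch. Math. Logic} 57 (2018), 159--184.

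\bibitem{MacWilliams} A. MacWilliams, On $2$-groups with no normal abelian subgroups of rank $3$, and their occurrence as Sylow $2$-subgroups of finite simple groups, \emph{Trans. Amer. Math. Soc.} 150 (1970), 345--408.

\bibitem{Niles} R. Niles, BN-pairs and finite groups with parabolic-type subgroups, \emph{J. Algebra} 75 (1982), 484--494.

\bibitem{Ryten} M. Ryten, \emph{Model theory of finite difference fields and simple groups}, PhD thesis, University of Leeds, 2007.

\bibitem{Tits} J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. 386, Springer, 1974.

\bibitem{Wagner2000} F. O. Wagner, \emph{Simple theories}, Kluwer, 2000.

\bibitem{Wagner2020} F. O. Wagner, Dimensional groups and fields, \emph{J. Symb. Log.} 85 (2020), 918--936.

\bibitem{Wilson} J. S. Wilson, On simple pseudofinite groups, \emph{J. London Math. Soc.} 51 (1995), 471--490.

\bibitem{Zou} T. Zou, Pseudofinite primitive permutation groups acting on one-dimensional sets, arXiv:1810.11139.

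\end{thebibliography}

\end{document}
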